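# L-equivalence detects abelian varieties and K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efimov proved rigidity and finiteness theorems for L-equivalence between two abelian varieties, and a finiteness theorem for L-equivalence between two K3 surfaces. We show that these theorems hold when the second variety is an arbitrary smooth projective variety. The reason is that numerical triviality of the canonical class is invariant under L-equivalence. We also prove that L-equivalent K3 surfaces are derived equivalent whenever the endomorphism ring of the transcendental lattice is a maximal order. Finally, we show that $\mathbb L-1$ is a zero divisor in the Grothendieck ring of complex varieties, and that the localized Grothendieck ring does not inject into its completion.

## 1. Introduction

We work over $\mathbb C$. Smooth projective varieties are connected unless stated otherwise. Put $\mathbb L=[\mathbb A^1]$ and $\mathcal M=K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$. Two varieties are *L-equivalent* if they have the same class in $\mathcal M$.

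### Previous results

Efimov [Ef] used the homomorphism from $\mathcal M$ to the Grothendieck group of the additive category of polarizable integral Hodge structures. It shows that L-equivalent smooth projective varieties have isomorphic rational Hodge structures, hence the same dimension and Hodge numbers. He proved the following.

* If $A,A'$ are L-equivalent abelian varieties and $\operatorname{End}A=\mathbb Z$, then $A\cong A'$ [Ef, Theorem 3.1]; see also [IMOU]. By [Ef, Theorem 2.3] and Steinitz's theorem, the same holds if $\operatorname{End}A$ is the ring of integers of a number field.
* An L-equivalence class contains only finitely many abelian varieties and only finitely many K3 surfaces [Ef, Theorems 3.2 and 3.4].

Meinsma [Me1] proved that very general L-equivalent K3 surfaces are derived equivalent. His argument assumes $\operatorname{End}T(X)=\mathbb Z$, where $T(X)$ is the transcendental lattice. There are analogues for cubic fourfolds in [BL, MM], and derived equivalent hyperkähler manifolds that are not L-equivalent in [Me2].

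These results compare two varieties already known to be of the same kind, and the Hodge realization cannot remove that restriction. For example, Kodaira's homotopy K3 surfaces include projective surfaces of Kodaira dimension one. By surjectivity of the period map, each has the integral Hodge structure and intersection form of a K3 surface.

### New results

For a projective K3 surface $X$, the algebra $F$ of Hodge endomorphisms of $T(X)_{\mathbb Q}$ is a number field [Za]. Let $\mathcal O_F$ be its ring of integers, and put $\widetilde T(X)=\mathcal O_F\cdot T(X)\subset T(X)_{\mathbb Q}$.

**Theorem A.** *Let $X$ be an abelian variety or a projective K3 surface. Let $Y$ be any smooth projective variety L-equivalent to $X$.*

1. *$Y$ is an abelian variety, respectively a K3 surface. Consequently, up to isomorphism, only finitely many smooth projective varieties are L-equivalent to $X$.*
2. *If $X$ is abelian and $\operatorname{End}X$ is the ring of integers of a number field, then $Y\cong X$. Some hypothesis is necessary: for every $m\ge1$ there are $2^m$ pairwise non-isomorphic, L-equivalent abelian varieties of dimension $2m$.*
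3. *If $X$ is a K3 surface, then $\widetilde T(X)$ and $\widetilde T(Y)$ are Hodge isometric. If $\operatorname{End}T(X)=\mathcal O_F$, then $D^b(X)\simeq D^b(Y)$.*

Part 3 allows real or complex multiplication by any field. Part 1 follows from a more general statement.

**Theorem B.** *Let $X,Y$ be L-equivalent smooth projective varieties, with $K_X$ nef. Then the nilpotent operators $c_1(X)\cup$ on $H^*(X,\mathbb C)$ and $c_1(Y)\cup$ on $H^*(Y,\mathbb C)$ have the same Jordan type. In particular, if $K_X$ is numerically trivial, so is $K_Y$.*

Efimov observed that his obstructions survive inverting monic polynomials in $\mathbb L$ [Ef, Remark 3.9]. We show that no invariant with this property determines L-equivalence. Let $\widehat{\mathcal M}$ be the completion of $\mathcal M$ for the dimension filtration. The question whether $\mathcal M\to\widehat{\mathcal M}$ is injective goes back to Denef and Loeser [DL], and to my knowledge it has remained open.

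**Theorem C.** *There are smooth projective rational threefolds $X,X'$ that are not L-equivalent, and a monic polynomial $P\in\mathbb Z[x]$, such that*
$$P(\mathbb L)\,([X]-[X'])=0\quad\text{in }K_0(\mathrm{Var}_{\mathbb C}).$$
*The map $\mathcal M\to\widehat{\mathcal M}$ is not injective. Moreover, $\mathbb L-1$ is a zero divisor in $K_0(\mathrm{Var}_{\mathbb C})$ and in $\mathcal M$.*

We do not decide whether derived equivalent K3 surfaces are always L-equivalent, nor the converse for non-maximal orders.

### Methods and credit

Theorems B and C use the decomposition theorems for quantum connections of Iritani [Ir] and Iritani–Koto [IK]. Extracting additive invariants from these theorems is the idea of the theory of *atoms* of Katzarkov, Kontsevich, Pantev and Yu [KKPY]. They also observed that a nef canonical class gives a single atom, and proposed enriching atoms by monodromy. It is known that atoms define a homomorphism on $K_0(\mathrm{Var}_{\mathbb C})$; see [Gy] and [Lec, Proposition 3.22]. Section 3 constructs the variant we need directly from [Ir, IK].

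The new ingredients are its application to L-equivalence in Section 4, a hermitian determinant invariant in Section 5, and a relation in the Grothendieck ring in Section 7.

## 2. Blow-up invariants

A *blow-up invariant* is a function $I$ from isomorphism classes of smooth projective varieties to an abelian group such that
$$I(\mathrm{Bl}_ZB)=I(B)+(r-1)I(Z),\qquad I(\mathbb P(\mathcal V))=r\,I(B).$$
Here $r\geq2$, $Z\subset B$ is smooth and connected of codimension $r$, and $\mathcal V$ is a vector bundle of rank $r$ on $B$. We extend $I$ additively to disjoint unions.

**Lemma 2.1.** *A blow-up invariant extends to a group homomorphism on $\mathcal M$ satisfying $I(\mathbb L\xi)=I(\xi)$.*

*Proof.* By Bittner [Bi], $K_0(\mathrm{Var}_{\mathbb C})$ is generated by smooth projective varieties, subject to $[\emptyset]=0$ and $[\mathrm{Bl}_ZB]-[D]=[B]-[Z]$, where $D$ is the exceptional divisor. Since $D$ is the projectivized normal bundle of $Z$, the function $I$ respects these relations. On generators,
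$$I(\mathbb L[B])=I(B\times\mathbb P^1)-I(B)=I(B).$$
So we may set $I(\mathbb L^{-n}\xi)=I(\xi)$. ∎

## 3. An invariant from the quantum connection

### 3.1. Differential modules

Let $\Omega$ be an algebraically closed field of characteristic zero. A *differential module* is a finite-dimensional $\Omega((z))$-vector space $M$ with an operator $\nabla$ satisfying the Leibniz rule for $z\partial_z$. It is *regular* if it has a $\nabla$-stable $\Omega[[z]]$-lattice. We use three standard facts; see [PS, Chapters 3, 5 and 6].

* **(D1)** A regular module has a basis in which $\nabla=z\partial_z+A$ with $A$ constant. The partition $\lambda(M)$ formed by the sizes of all Jordan blocks of $A$ depends only on $M$.
* **(D2)** Every module has a largest regular submodule, its slope-zero part. Its formation commutes with direct sums and with extension of $\Omega$.
* **(D3)** If an algebraic connection on $\operatorname{Spec}\Omega[z^{\pm1}]$ is regular at both $0$ and $\infty$, then its partitions at these two points agree.

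For (D3) over $\mathbb C$, both partitions are the Jordan type of the monodromy. The general case follows by embedding a finitely generated field of definition in $\mathbb C$.

Let $U,\mu$ be $n\times n$ matrices over a domain $R\subset\Omega$. Consider
$$M=\Omega((z))^n,\qquad \nabla=z\partial_z-z^{-1}U+\mu .$$
For $u\in\Omega$, let $M_u$ be the largest regular submodule of $(M,\nabla+u/z)$.

If $u$ is not an eigenvalue of $U$, then $\nabla+u/z$ lowers the $z$-adic order of every nonzero vector by one. It therefore preserves no lattice in a nonzero submodule, and $M_u=0$. So we can define
$$\mathfrak a(U,\mu)=\sum_{u:\,M_u\neq0}[\lambda(M_u)]$$
in the free abelian group on nonempty partitions.

This element depends only on the isomorphism class of $M$. By (D2), it is unchanged by injective homomorphisms of the coefficient domain $R$. Also by (D2),
$$\mathfrak a(U\oplus U',\mu\oplus\mu')=\mathfrak a(U,\mu)+\mathfrak a(U',\mu')\tag{3.1}$$
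whenever $U$ and $U'$ have no common eigenvalue.

### 3.2. The quantum connection

Let $X$ be smooth projective. Let $\star_\tau$ be the big quantum product on the full cohomology $H^*(X,\mathbb C)$, at an even parameter $\tau=\sum\tau^i\phi_i\in H^{\mathrm{ev}}(X)$. Its coefficients lie in the domain $\mathbb C[[Q,\tau]]$, where the Novikov monomials $Q^d$ are indexed by effective curve classes modulo torsion. Put
$$\mathrm{Eu}=c_1(X)+\sum_i\Big(1-\frac{\deg\phi_i}2\Big)\tau^i\phi_i,\qquad U_X=\mathrm{Eu}\star_\tau,\qquad \mu_X|_{H^k}=\frac{k-\dim X}{2}.$$
The quantum connection in the $z$-direction is $z\partial_z-z^{-1}U_X+\mu_X$. Define
$$\mathfrak a(X)=\mathfrak a(U_X,\mu_X).$$

Write $\tau=\tau'+\tau''$, where $\tau''$ is the component in $H^2$, and let $t$ be the coordinate on $H^0$. By the unit axiom, $U_X-t\cdot\mathrm{id}$ is independent of $t$. Let $R_X\subset\mathbb C[[Q,\tau]]$ be the $\mathbb C$-algebra generated by the entries of $U_X$. By the unit, divisor and dimension axioms, each element of $R_X$ has the form
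$$f=\sum_d f_d(\tau')\,Q^d e^{\tau''\cdot d},\qquad\text{with every $f_d$ a polynomial.}\tag{3.2}$$

We now state the two decomposition theorems together. Consider either of the following situations:

* $W=\mathrm{Bl}_ZB$ with $Z$ of codimension $r$, and $(X_1,\dots,X_r)=(B,Z,\dots,Z)$;
* $W=\mathbb P(\mathcal V)$ with $\mathcal V$ of rank $r$ on $B$, and $(X_1,\dots,X_r)=(B,\dots,B)$.

In the second case, twist $\mathcal V$ so that its dual is globally generated. Let $\iota_j:X_j\to B$ be the inclusion or the identity. For a suitable integer $N$, put
$$\kappa=\mathbb C((q^{-1/N})),\qquad S=\kappa[[Q,\tau]],$$
where $Q$ is the Novikov variable of $B$ and $\tau\in H^{\mathrm{ev}}(W)$. The ring $S$ is a domain.

**Theorem 3.1** ([Ir, Theorem 1.1], [IK, Theorem 1.7]; details in §5 of each paper). *There are elements $\varsigma_j\in H^{\mathrm{ev}}(X_j)\otimes S$ and homomorphisms $\rho:R_W\to S$ and $\rho_j:R_{X_j}\to S$ with the following properties.*

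* *(a) The map $\tau\mapsto(\varsigma_1,\dots,\varsigma_r)$ is a formal invertible change of variables over $\kappa[[Q]]$. That is, the components of the $s_j=\varsigma_j-\varsigma_j|_{\tau=0}$ are coordinates: $S=\kappa[[Q]][[s_1,\dots,s_r]]$.*
* *(b) The map $\rho$ fixes $\tau$ and sends distinct Novikov monomials of $W$ to distinct monomials in $Q,q$.*
* *(c) The map $\rho_j$ is pullback along $\varsigma_j$. It substitutes $\varsigma_j$ for the parameter in (3.2), and $Q^{\iota_{j*}d}q^{\ell_j(d)}$ for $Q^d$, where $\ell_j$ is linear.*
* *(d) An invertible matrix over $S[[z]]$ intertwines*
$$z\partial_z-z^{-1}\rho(U_W)+\mu_W\quad\text{and}\quad\bigoplus_{j=1}^r\big(z\partial_z-z^{-1}\rho_j(U_{X_j})+\mu_{X_j}\big).$$

We have specialized the cited statements by setting the odd coordinates to zero and identifying curve classes that differ by torsion. We have also enlarged graded completions to ordinary ones. The exponentials in (c) make sense because the $H^2$-component of $\varsigma_j|_{Q=\tau=0}$ contains no positive power of $q$.

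**Proposition 3.2.** *$\mathfrak a$ is a blow-up invariant.*

*Proof.* By (d) and (3.1), it suffices to show that $\rho$ and the $\rho_j$ are injective, and that the matrices $\rho_j(U_{X_j})$ have pairwise disjoint spectra.

The map $\rho$ is injective by (b). Let $0\ne f\in R_{X_j}$ be written as in (3.2). Fix an ample class $\omega$ on $B$. Its restriction to $X_j$ is ample. So among the $d$ with $f_d\ne0$, the number $\omega\cdot\iota_{j*}d$ attains a minimum $m$, at finitely many $d$.

Put $b=\varsigma_j|_{Q=\tau=0}$. In the coordinates of (a), the part of $\rho_j(f)$ of degree $m$ in $Q$ is
$$\sum_{\omega\cdot\iota_{j*}d=m}c_d\,Q^{\iota_{j*}d}\,f_d(b'+s_j')\,e^{s_j''\cdot d},\qquad c_d\in\kappa^\times.$$
Distinct classes $d$ give distinct linear forms $s_j''\cdot d$. Their exponentials are linearly independent over the domain $\kappa[Q][s_j']$. Hence this sum is nonzero, and $\rho_j$ is injective.

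Let $\Omega$ be an algebraic closure of $\operatorname{Frac}S$. Let $t_j$ be the $H^0$-component of $s_j$, and extend the coordinate derivation $\partial=\partial/\partial t_j$ to $\Omega$. It kills the entries of $\rho_j(U_{X_j})-t_j\cdot\mathrm{id}$, and those of $\rho_k(U_{X_k})$ for $k\neq j$. In characteristic zero, an element algebraic over $\ker\partial$ lies in $\ker\partial$. Thus $\partial u=1$ for each eigenvalue $u$ of $\rho_j(U_{X_j})$, while $\partial u=0$ for each eigenvalue of $\rho_k(U_{X_k})$. The spectra are disjoint. ∎

## 4. Proof of Theorem B

Let $\lambda_X$ be the Jordan type of $c_1(X)\cup$ on $H^*(X,\mathbb C)$. It is a partition of $\dim H^*(X)$. Take $\Omega\supset\mathbb C[[Q,\tau]]$, and let $(M,\nabla)$ be the differential module attached to $(U_X,\mu_X)$. Let $\Delta$ act on $H^k(X)$ by $\lfloor k/2\rfloor$.

**Lemma 4.1.** *Let $X$ be any smooth projective variety. If $M_u=M$ for some $u\in\Omega$, then $\lambda(M_u)=\lambda_X$.*

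*Proof.* The connection $\nabla+u/z$ is defined over $\Omega[z^{\pm1}]$. It is regular at $0$ by hypothesis, and at $\infty$ by its form. By (D3), we may compute its partition at $\infty$.

The standard fundamental solution of the quantum connection [IK, §2.2] is a matrix $\mathcal S=\mathrm{id}+O(z^{-1})$ over $\Omega[[z^{-1}]]$ satisfying
$$\mathcal S\circ\nabla=\nabla_0\circ\mathcal S,\qquad \nabla_0=z\partial_z-z^{-1}c_1(X)\cup{}+\mu_X.$$
Hence $e^{-u/z}\mathcal S$ is an isomorphism from $\nabla+u/z$ to $\nabla_0$ over $\Omega((z^{-1}))$. Moreover,
$$z^{\Delta}\nabla_0z^{-\Delta}=z\partial_z-c_1(X)\cup{}+(\mu_X-\Delta).$$
The operator $\mu_X-\Delta$ is scalar on even cohomology and scalar on odd cohomology. So the constant matrix on the right has Jordan type $\lambda_X$. ∎

**Lemma 4.2.** *If $K_X$ is nef, then $\mathfrak a(X)=[\lambda_X]$.*

*Proof.* We use the degree argument of [KKPY]. Consider the term of $\alpha\star_\tau\beta$ with curve class $d$ and additional insertions $\phi_{i_1},\dots,\phi_{i_k}$. It has cohomological degree
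$$\deg\alpha+\deg\beta+2K_X\cdot d+\sum_a(\deg\phi_{i_a}-2).$$
Additional insertions of degree zero contribute nothing, and $K_X\cdot d\ge0$. So every nonzero term has degree at least $\deg\alpha+\deg\beta$.

Since $\mathrm{Eu}-t\cdot1\in H^{\ge2}$, we get $U_X=t\cdot\mathrm{id}+\sum_{k\ge1}U_k$, where $U_k$ raises degree by $2k$. Thus $t$ is the only eigenvalue of $U_X$. Furthermore,
$$z^\Delta(\nabla+t/z)z^{-\Delta}=z\partial_z+\mu_X-\Delta-\sum_{k\ge1}z^{k-1}U_k$$
is regular at $0$. Hence $M_t=M$, and Lemma 4.1 applies. ∎

*Proof of Theorem B.* By Lemma 2.1, Proposition 3.2 and Lemma 4.2,
$$\mathfrak a(Y)=\mathfrak a(X)=[\lambda_X].$$
So, for the differential module $M$ of $Y$, there is a $u$ with $\lambda(M_u)=\lambda_X$. L-equivalent varieties have the same Betti numbers, so
$$\dim M_u=\dim H^*(X)=\dim H^*(Y)=\dim M.$$
Lemma 4.1, applied to $Y$, gives $\lambda_Y=\lambda_X$. Finally, the canonical class is numerically trivial exactly when all parts of this partition equal $1$. ∎

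## 5. A hermitian determinant

Efimov's realization forgets the intersection form. We show that a determinant of this form is preserved by L-equivalence.

Fix a projective K3 surface $X$, and regard transcendental lattices as Hodge structures of weight zero by a Tate twist. Put
$$V=T(X)_{\mathbb Q},\qquad F=\operatorname{End}V,\qquad \mathcal O=\mathcal O_F,\qquad \Lambda=\widetilde T(X).$$
The Hodge structure $V$ is simple and not of Tate type. Taking adjoints for the intersection form defines an involution of the field $F$, possibly the identity.

Let $H$ be a torsion-free polarizable integral Hodge structure of weight zero. Its $V$-isotypic part
$$H_V=\operatorname{Hom}(V,H_{\mathbb Q})\otimes_FV\subset H_{\mathbb Q}$$
is functorially an $F$-vector space, because $F$ is commutative. Put $H^\circ=H\cap H_V$, and define
$$i(H)=[\mathcal OH^\circ:H^\circ],\qquad N(H)=\{f\in\operatorname{Hom}(V,H_{\mathbb Q}):f(\Lambda)\subset\mathcal OH^\circ\}.$$
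Then $N(H)$ is a finitely generated projective $\mathcal O$-module spanning $\operatorname{Hom}(V,H_{\mathbb Q})$. The functor $N$ commutes with direct sums, and $i$ is multiplicative on direct sums.

For a smooth projective variety $W$, put
$$H(W)=\bigoplus_kH^{2k}(W,\mathbb Z)(k)/\text{torsion},$$
with its Poincaré pairing. For $f,g\in\operatorname{Hom}(V,H(W)_{\mathbb Q})$, set $h(f,g)=f^\dagger g\in F$, where $f^\dagger$ is the adjoint of $f$. This is a hermitian form. It is nondegenerate: since $V$ is self-dual, its isotypic part is orthogonal to all other isotypic parts.

Consider pairs consisting of an invertible $\mathcal O$-module and a nondegenerate $F$-valued hermitian form on it. Their isomorphism classes form a group under tensor product. Let $\mathcal H$ be its quotient by the class of $(\mathcal O,\langle-1\rangle)$. Define
$$\delta(W)=\det\big(N(H(W)),h\big)\in\mathcal H,\qquad i(W)=i(H(W))\in\mathbb Q_{>0}^\times.$$
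Here $\det$ is the top exterior power over $\mathcal O$, equipped with the Gram determinant form.

**Proposition 5.1.** *$\delta$ and $i$ are blow-up invariants, written multiplicatively.*

*Proof.* Let $\zeta$ be the relative hyperplane class of a projective bundle. There is a decomposition of integral Hodge structures
$$H(\mathbb P(\mathcal V))=\bigoplus_{a=0}^{r-1}\zeta^aH(B).$$
The pairing between summands $a$ and $b$ vanishes if $a+b<r-1$. It equals the pairing of $B$ if $a+b=r-1$. Thus $N(H(\mathbb P(\mathcal V)))=N(H(B))^{\oplus r}$, and its Gram matrix is block anti-triangular, with the Gram matrix for $B$ in each antidiagonal block. Taking determinants gives $\delta(\mathbb P(\mathcal V))=\delta(B)^r$, since signs are trivial in $\mathcal H$.

For a blow-up, let $j:D\hookrightarrow\mathrm{Bl}_ZB$ be the exceptional divisor and $p:D\to Z$ its projection. Then
$$H(\mathrm{Bl}_ZB)=H(B)\oplus\bigoplus_{a=0}^{r-2}j_*\big(\zeta^ap^*H(Z)\big).$$
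The first summand is orthogonal to the others, because $p_*\zeta^a=0$ for $a\le r-2$. On the others, the pairing is
$$\big(j_*(\zeta^ap^*x),\,j_*(\zeta^bp^*y)\big)=-\int_D\zeta^{a+b+1}p^*(xy).$$
This vanishes if $a+b<r-2$, and equals $-(x,y)_Z$ if $a+b=r-2$. As before, $\delta(\mathrm{Bl}_ZB)=\delta(B)\delta(Z)^{r-1}$.

The same two decompositions prove the assertion for $i$. ∎

## 6. Proof of Theorem A

**Part 1.** By Theorem B, $K_Y$ is numerically trivial. Also, $Y$ has the Hodge numbers of $X$.

If $X$ is a K3 surface, then $Y$ is a surface with $h^{1,0}=0$ and $h^{2,0}=1$. A numerically trivial line bundle with a nonzero section is trivial. Hence $Y$ is a K3 surface.

If $X$ is abelian of dimension $g$, then $\dim Y=h^{1,0}(Y)=g$. By Yau's theorem, $Y$ has a Ricci-flat Kähler metric. By Bochner's principle, its holomorphic one-forms are parallel, so they trivialize the cotangent bundle. The Albanese map is therefore finite étale, and $Y$ is an abelian variety.

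Finiteness now follows from [Ef, Theorems 3.2 and 3.4].

**Part 2.** The first assertion follows from Part 1 and Efimov's rigidity theorem recalled in the introduction.

For the examples we use a theorem of Shinder and Zhang [SZ, Theorem 3.2]. It says that if $A\to C$ is a relatively minimal projective elliptic surface of multisection index five, then
$$\mathbb L^4\big([A]-[\operatorname{Jac}^2(A/C)]\big)=0.$$

Take non-isogenous elliptic curves $E,E'$ without complex multiplication, and points $e\in E$, $e'\in E'$ of order five. For $k=1,2$, put
$$A_k=(E\times E')/\langle(ke,e')\rangle\longrightarrow C=E'/\langle e'\rangle.$$
These are $E$-torsors over $C$, induced from the $\mathbb Z/5$-torsor $E'\to C$. The class of $A_2$ is twice that of $A_1$, so $A_2\cong\operatorname{Jac}^2(A_1/C)$.

The image of $\{0\}\times E'$ in $A_1$ is a multisection of degree five. A section would give a morphism $s:E'\to E$ with $s(y+e')=s(y)+e$. This is impossible, since all morphisms $E'\to E$ are constant. So the index is five, and $A_1,A_2$ are L-equivalent.

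Suppose that $A_1\cong A_2$. After a translation, the isomorphism is a group homomorphism. It preserves the subgroups $E$ and $E'$, as these are non-isogenous, and it acts on each by a sign. It therefore lifts to an automorphism $(\pm1,\pm1)$ of $E\times E'$ carrying $\langle(e,e')\rangle$ to $\langle(2e,e')\rangle$. This forces $2\equiv\pm1\pmod5$, a contradiction.

Now build $m$ such pairs from $2m$ pairwise non-isogenous curves, and take the products of one member from each pair. These $2^m$ products are L-equivalent. An isomorphism of abelian varieties between two of them must preserve the factors, so they are pairwise non-isomorphic.

**Part 3.** By Part 1, $Y$ is a K3 surface. The Hodge realization gives $T(Y)_{\mathbb Q}\cong V$ as Hodge structures. In the notation of Section 5, it follows that $H(Y)^\circ=T(Y)$ and $\mathcal OH(Y)^\circ=\widetilde T(Y)$.

For $X$ we have $N(H(X))=\mathcal O$ and $h(1,1)=1$, so $\delta(X)$ is trivial. By Lemma 2.1 and Proposition 5.1, $\delta(Y)$ is trivial too. Since $N(H(Y))$ has rank one, it has a generator $f$ with $f^\dagger f=\pm1$. Thus $f:\widetilde T(X)\to\widetilde T(Y)$ is a Hodge morphism with $(fx,fy)=\pm(x,y)$. On both surfaces, $(\sigma,\bar\sigma)>0$ for a nonzero holomorphic two-form $\sigma$. Hence the sign is $+$.

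Exchanging $X$ and $Y$ gives an isometric embedding $g:\widetilde T(Y)\to\widetilde T(X)$. The composite $gf$ is an isometry, so it has determinant $\pm1$ and is bijective on $\widetilde T(X)$. As $g$ is injective, $f$ is bijective. This proves the first assertion.

If $\operatorname{End}T(X)=\mathcal O$, then $i(X)=1$, and so $i(Y)=1$. Thus $\widetilde T(X)=T(X)$ and $\widetilde T(Y)=T(Y)$. By the theorem of Mukai and Orlov [Or, Theorem 3.3], K3 surfaces with Hodge isometric transcendental lattices are derived equivalent. ∎

## 7. Proof of Theorem C

We construct two non-isomorphic finite $G$-sets with isomorphic permutation lattices, and compare the classes of the associated tori. Such integral Gassmann relations were used by Prasad [Pr] to construct curves with isomorphic Jacobians; see also [AKMS]. Step 2 is a version of Rökaeus's formula for the class of a quasi-split torus [Rö].

### Step 1. An integral relation

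For $p=2,3$, put $G_p=(\mathbb Z/p)^2$ and consider the $G_p$-sets
$$A_p=G_p\sqcup\{p\text{ fixed points}\},\qquad B_p=\bigsqcup_{|K|=p}G_p/K,$$
where $K$ runs over the $p+1$ subgroups of order $p$.

Over $R=\mathbb Z[1/p]$, write $R[G_p/K]=R\oplus I_K$, with $I_K$ the augmentation kernel. The idempotent decomposition of the group ring is $R[G_p]=R\oplus\bigoplus_KI_K$. Therefore $R[A_p]\cong R[B_p]$.

Clearing denominators gives equivariant maps
$$f_p:\mathbb Z[A_p]\to\mathbb Z[B_p],\qquad g_p:\mathbb Z[B_p]\to\mathbb Z[A_p],$$
whose two composites are multiplication by the same power of $p$. By Bézout's identity, we can multiply $g_2$ and $g_3$ by integers so that these composites become integers $n_2,n_3$ with $n_2-n_3=1$.

Put $G=G_2\times G_3$ and
$$\Sigma=(A_2\times A_3)\sqcup(B_2\times B_3),\qquad \Sigma'=(B_2\times A_3)\sqcup(A_2\times B_3).$$
Both sets have $144$ elements. The matrices
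$$\begin{pmatrix}f_2\otimes1&1\otimes g_3\\1\otimes f_3&g_2\otimes1\end{pmatrix},\qquad
\begin{pmatrix}g_2\otimes1&-1\otimes g_3\\-1\otimes f_3&f_2\otimes1\end{pmatrix}$$
define mutually inverse equivariant maps between $\mathbb Z[\Sigma]$ and $\mathbb Z[\Sigma']$. Hence there is a $G$-equivariant isomorphism of tori
$$\mathbb G_m^\Sigma\cong\mathbb G_m^{\Sigma'}.\tag{7.1}$$

Let $\mathrm{Burn}(G)$ be the Burnside ring of finite $G$-sets. Its elements are determined by their *marks* $\varphi_H$, where $\varphi_H([\Phi])=|\Phi^H|$ for $H\le G$. Put
$$\theta=[\Sigma]-[\Sigma']=([A_2]-[B_2])([A_3]-[B_3]).$$
The marks of $[A_p]-[B_p]$ are $0$ at proper subgroups of $G_p$, and $p$ at $G_p$. Every subgroup of $G$ is a product of subgroups of $G_2$ and $G_3$. Thus
$$\varphi_H(\theta)=0\quad(H\ne G),\qquad \varphi_G(\theta)=6.\tag{7.2}$$
In particular, $\Sigma$ and $\Sigma'$ are isomorphic as $H$-sets for every proper subgroup $H$.

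The free orbit has coefficient $1$ in $\theta$. Hence any element of $\mathrm{Burn}(G)$ whose marks vanish at all proper subgroups is an *integer* multiple of $\theta$.

### Step 2. Classes of tori

Choose a connected étale $G$-cover $\Gamma\to\Gamma/G$ of a smooth projective curve of genus two. For a quasi-projective $G$-variety $V$, put
$$\beta(V)=[(V\times\Gamma)/G]\in K_0(\mathrm{Var}_{\mathbb C}).$$
This is additive on $G$-stable stratifications. An equivariant vector bundle of rank $m$ on $V$ descends to the free quotient $(V\times\Gamma)/G$, so $\beta$ of its total space is $\mathbb L^m\beta(V)$. Extend $\beta$ additively to $\mathrm{Burn}(G)[x]$ by $\beta([\Phi]x^m)=\beta(\Phi)\mathbb L^m$.

For a finite $G$-set $\Phi$, let $\mathrm{Ch}_{k,m}$ be the $G$-set of chains of subsets
$$\Phi=\Phi_0\supsetneq\Phi_1\supsetneq\dots\supsetneq\Phi_k,\qquad |\Phi_k|=m.$$
Define $t_\Phi=\sum_{k,m}(-1)^k[\mathrm{Ch}_{k,m}]x^m$. We claim that
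$$\beta(\mathbb G_m^\Phi)=\beta(t_\Phi),\qquad \varphi_H(t_\Phi)=\prod_{O\in\Phi/H}(x^{|O|}-1).\tag{7.3}$$

For the first identity, let $V_k$ be the disjoint union of the affine spaces $\mathbb A^{\Phi_k}$ over all chains of length $k$. Let $V_k^\circ\subset V_k$ be the union of their open tori. Stratify $V_k\setminus V_k^\circ$ by the support of a vector, and append this support to the chain. This gives
$$\beta(V_k)=\beta(V_k^\circ)+\beta(V_{k+1}^\circ).$$
The alternating sum telescopes to $\beta(V_0^\circ)=\beta(\mathbb G_m^\Phi)$. Since $\beta(V_k)=\sum_m\beta(\mathrm{Ch}_{k,m})\mathbb L^m$, the first identity follows.

For the second identity, the chains fixed by $H$ are the chains of $H$-stable subsets. These subsets form the Boolean lattice on $\Phi/H$. By Hall's formula for the Möbius function, the signed count of chains ending at $\Psi$ is $(-1)^{|(\Phi\setminus\Psi)/H|}$. Multiplying by $x^{|\Psi|}$ and summing over $\Psi$ gives the product in (7.3).

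### Step 3. The annihilating polynomial

By (7.2) and (7.3), the marks of $t_{\Sigma'}-t_\Sigma$ vanish at all proper subgroups. By Step 1,
$$t_{\Sigma'}-t_\Sigma=P(x)\,\theta\quad\text{for some }P\in\mathbb Z[x].$$
Taking the mark at $G$ gives
$$6P(x)=\prod_{O\in\Sigma'/G}(x^{|O|}-1)-\prod_{O\in\Sigma/G}(x^{|O|}-1).$$
The set $\Sigma$ has six fixed points and $\Sigma'$ has none. So the right side has leading term $6x^{143}$, and $P$ is monic.

Put $C=(\Sigma\times\Gamma)/G$ and $C'=(\Sigma'\times\Gamma)/G$. These are disconnected smooth projective curves. By (7.1) and (7.3), the element $\xi=[C]-[C']=\beta(\theta)$ satisfies
$$P(\mathbb L)\,\xi=0\quad\text{in }K_0(\mathrm{Var}_{\mathbb C}).\tag{7.4}$$

### Step 4. Non-vanishing

An orbit of size $m$ gives a component of genus $m+1$. By Lemma 4.2, the invariant $\mathfrak a$ of this component is the class of a single partition of $2m+4$. An orbit of size $36$ occurs once in $\Sigma$ and does not occur in $\Sigma'$. Therefore $\mathfrak a(\xi)\neq0$, and so $\xi\ne0$ in $\mathcal M$.

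Embed each of $C$ and $C'$ in $\mathbb P^3$, and put $X=\mathrm{Bl}_C\mathbb P^3$ and $X'=\mathrm{Bl}_{C'}\mathbb P^3$. Then $[X]-[X']=\mathbb L\xi$. This class is nonzero in $\mathcal M$, and it is killed by $P(\mathbb L)$. Since $P$ is monic, $P(\mathbb L)$ is invertible in $\mathbb Z((\mathbb L^{-1}))$, hence in $\widehat{\mathcal M}$. So $[X]=[X']$ in $\widehat{\mathcal M}$.

Finally, write $P(x)=(x-1)^kP_1(x)$ with $P_1(1)\ne0$, and put $\eta=P_1(\mathbb L)\xi$. The target of $\mathfrak a$ is torsion-free, so
$$\mathfrak a(\eta)=P_1(1)\,\mathfrak a(\xi)\ne0.$$
Thus $\eta$ is nonzero in both $K_0(\mathrm{Var}_{\mathbb C})$ and $\mathcal M$, while $(\mathbb L-1)^k\eta=0$ by (7.4). Hence $\mathbb L-1$ is a zero divisor in both rings. ∎
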